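# Soliton resolution without symmetry for the energy-critical inhomogeneous cubic wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider solutions of $\partial_t^2u-\Delta u=|x|^{-1}u^3$ in three space dimensions that stay bounded in the energy space. They may be global or blow up in finite time. We prove that, after subtracting one free wave, every such solution converges in the energy norm, continuously in time, to the set of decoupled sums of stationary solutions. No symmetry, smallness or nondegeneracy is assumed.

## 1. Introduction

Write $r=|x|$, $\omega=x/r$ and $\Box=\partial_t^2-\Delta$. Fix a real function $\kappa\in C^\infty(S^2)$. We study real solutions of
$$\Box u=F(u):=\kappa(\omega)\,r^{-1}u^3,\qquad x\in\mathbb R^3. \tag{1.1}$$
The main case is $\kappa=1$. The equation is critical in $\mathcal H=\dot H^1\times L^2$. We write $\vec u=(u,\partial_tu)$ and $f_\lambda=\lambda^{-1/2}f(\cdot/\lambda)$, and use the same subscript for the unitary dilation of $\mathcal H$.

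A *solution* on an interval $I$ satisfies $\vec u\in C(I;\mathcal H)$ and $r^{-1/3}u\in L^3_{\rm loc}(I;L^6)$. A *free wave* is a finite-energy solution of $\Box v=0$. A *stationary solution* is a $Q\in\dot H^1$ with $-\Delta Q=F(Q)$. For $\kappa=1$, the stationary solutions include $W=(1+r/2)^{-1}$ and nonradial sign-changing solutions.

**Theorem 1 (resolution).** Let $u$ be a solution of (1.1) on $[0,T_+)$, where $T_+\le\infty$, with $\sup_t\|\vec u(t)\|_{\mathcal H}<\infty$. Put $\ell(t)=t$ if $T_+=\infty$, and $\ell(t)=T_+-t$ otherwise. There is a free wave $v$ such that **every** sequence $t_n\uparrow T_+$ has a subsequence along which
$$\vec u(t_n)=\vec v(t_n)+\sum_{j=1}^J\big((Q_j)_{\lambda_{j,n}},0\big)+o_{\mathcal H}(1). \tag{1.2}$$
Here $J\ge0$, the $Q_j$ are nonzero stationary solutions, and $\lambda_{1,n}\ll\dots\ll\lambda_{J,n}\ll\ell(t_n)$.

In particular, $\|\partial_t(u-v)(t)\|_{L^2}\to0$ as $t\to T_+$. The main step also shows that every bounded nonstationary solution on $\mathbb R$ radiates.

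**Theorem 2 (rigidity).** Let $u$ be a solution on $\mathbb R$, bounded in $\mathcal H$. Suppose that $\langle\vec u(t),\vec\phi(t)\rangle_{\mathcal H}\to0$ as $t\to\pm\infty$ for every free wave $\phi$. Then $u$ is stationary.

Theorem 1 allows $J$ and the $Q_j$ to depend on the sequence. For any number of ground states, they do not.

**Corollary 3.** Let $\kappa=1$. Suppose (1.2) holds along one sequence with $Q_j=\iota_jW$, $\iota_j=\pm1$. Then there are scales $\lambda_1(t)\ll\dots\ll\lambda_J(t)$ such that
$$\vec u(t)=\vec v(t)+\sum_{j=1}^J(\iota_jW_{\lambda_j(t)},0)+o_{\mathcal H}(1)\quad\text{as }t\to T_+.$$

### Previous results

For the energy-critical inhomogeneous Schrödinger equation, nonradial scattering below the ground state was proved by Guzmán–Murphy [GM] for the nonlinearity $|x|^{-1}|u|^2u$. Park [P] extended this to $n\ge3$ and weights $|x|^{-b}$ with $0<b<\min(2,n/2)$.

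For the homogeneous energy-critical wave equation, the following is known.

- Radial resolution is due to Duyckaerts–Kenig–Merle in odd dimensions [DKM1, DKM3] and to Jendrej–Lawrie in all dimensions $\ge4$ [JL].
- Without symmetry, Duyckaerts–Jia–Kenig–Merle [DJKM] proved resolution along a well-chosen sequence of times. They identified the main obstacle to resolution at all times as proving that collisions radiate.
- Solutions with the compactness property were shown in [DKM2] to be solitary waves, under a nondegeneracy assumption.
- Chen–Holmer–Shen [CHS] proved all-time resolution for global solutions with one nondegenerate core. They also showed that the limiting profile can depend on the sequence of times.
- The recent preprint [C] studies prescribed-time and conformal resolution for forward-global solutions of the 3D quintic equation. I have seen only excerpts of it, and I make no claim about that equation.

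Convergence to the set of multi-bubbles, as in Theorem 1, is the form of resolution known for nonradial heat flows [JLS, A].

I know of no earlier nonradial resolution result for (1.1), even along one sequence of times. Theorem 1 covers every sequence, any number of possibly degenerate bubbles, and finite-time blow-up. The proof uses that $F$ is a polynomial, so I make no claim for other weights $|x|^{-b}$.

### Method

The starting point is the idea behind [P], which goes back to [MMZ, GM]. Because the coefficient decays, a wave that is far from the origin relative to its wavelength behaves linearly. Only dilations about the origin can then destroy compactness.

Those papers use this idea to locate a minimal counterexample below the ground state. We use it at all energies. It controls the remainder in (1.2) (§2), and it makes every limit of $u$ smooth away from $x=0$ (§3).

Such a limit has an expansion at spatial infinity (§4) whose coefficients are polynomials in time. This forces a drifting bubble to expand like $t^\gamma$ with $\gamma<1$, which a virial identity forbids (§5). An exterior energy argument in the spirit of [DKM1] finishes the proof (§6).

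## 2. Only dilations matter

By the Sobolev and Hardy inequalities,
$$\|rF(f)\|_2+\|F(f)\|_{\dot H^{-1}}\lesssim\|\nabla f\|_2^3 .$$
Hence nonzero stationary solutions satisfy $\|\nabla Q\|_2\ge c_0>0$. By Rellich's theorem, $F:\dot H^1\to\dot H^{-1}$ is weakly sequentially continuous.

For a spacetime set $\Omega$, let $\|f\|_{S(\Omega)}=\|1_\Omega\, r^{-1/3}f\|_{L^3_tL^6_x}$. Then
$$\|1_\Omega\, r^{-1}f_1f_2f_3\|_{L^1L^2}\le\prod_i\|f_i\|_{S(\Omega)}. \tag{2.1}$$
The Hölder and Sobolev inequalities in Lorentz spaces give $\|r^{-1/3}f\|_6\lesssim\||D|^{1/3}f\|_6$. Together with the Strichartz estimate for the pair $(3,6)$ [GV], this yields
$$\|h\|_{S(I\times\mathbb R^3)}\lesssim\||D|^{1/3}h\|_{L^3_IL^6}\lesssim\|\vec h(t_0)\|_{\mathcal H}+\|\Box h\|_{L^1_IL^2}. \tag{2.2}$$
Local well-posedness follows by contraction. Throughout, $\mathcal C=\{r>|t|\}$, and $P_N$ are the Littlewood–Paley projections.

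**Lemma 2.1.**

(a) For time-independent $Q\in\dot H^1$, we have $\|Q\|_{S(\mathcal C)}\lesssim\|\nabla Q\|_2$.

(b) Let $\phi_n$ be free waves of bounded energy such that $(\vec\phi_n(0))_{\lambda_n}\rightharpoonup0$ for every sequence $\lambda_n>0$. Then $\|\phi_n\|_{S(\mathcal C)}\to0$.

*Proof.* For dyadic $R$, let $s_R(f)=\|f\|_{S(\mathcal C\cap\{R\le r<2R\})}$. Then $\|f\|_{S(\mathcal C)}^3\le\sum_Rs_R(f)^3$.

For (a), note that $s_R(Q)\lesssim\|Q\|_{L^6(r\sim R)}\lesssim\||\nabla Q|+|Q|/r\|_{L^2(r\sim R)}$.

For (b), Bernstein's inequality and (2.2) give
$$s_R(P_N\phi)\lesssim\min\{(RN)^{1/2},(RN)^{-1/3}\}\,\|P_N\vec\phi(0)\|_{\mathcal H}.$$
By Schur's test, $\sum_Rs_R(\phi_n)^2$ is bounded. So it suffices to show that $s_{R_n}(\phi_n)\to0$ for every sequence $R_n$, and by scaling we may take $R_n=1$. For fixed $N$, we have $P_N\phi_n\to0$ pointwise and boundedly. The displayed bound lets us sum over $N$. ∎

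## 3. Non-radiative solutions are smooth away from the origin

Let $\mathcal U_A$ be the set of $u$ on $\mathbb R\times\mathbb R^3$ such that $\vec u$ is weakly continuous, $\|\vec u(t)\|_{\mathcal H}\le A$, and $\Box u=f:=1_I(t)F(u)$ for some interval $I$. The function $z=|D|u+i\partial_tu\in L^2$ satisfies
$$e^{it|D|}z(t)=z(0)+i\int_0^te^{is|D|}f(s)\,ds, \tag{3.1}$$
where the integral is taken in $\dot H^{-1}$. A *radiation* $z^\pm$ of $u$ is any weak limit of $e^{it|D|}z(t)$ along a sequence $t\to\pm\infty$.

Call $U$ *non-radiative* (with bound $A$) if there are $u_n\in\mathcal U_A$ with radiations $z_n^\pm\rightharpoonup0$ such that, for every $t$,
$$\vec u_n(t)\rightharpoonup\vec U(t)\ \text{ in }\mathcal H,\qquad f_n(t)\rightharpoonup F(U(t))\ \text{ in }\dot H^{-1}.$$
Such a $U$ solves (1.1) in distributions on $\mathbb R^{1+3}$. The class is invariant under scaling and time translation.

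Call $U$ *tame* if it is a smooth solution of (1.1) on $\mathbb R\times(\mathbb R^3\setminus0)$ and
$$|\partial_{t,x}^\beta U|\le C_\beta\, r^{-1/2-|\beta|}\quad\text{for all }\beta. \tag{3.2}$$
These bounds are invariant under scaling and time translation. Tame solutions with given constants form a compact set in $C^\infty_{\rm loc}$.

**Proposition 3.1.** Every non-radiative $U$ is tame.

*Proof.* We split into incoming and outgoing waves, as in the Enss method and in Tao [T].

*Step 1: a representation formula.* Fix $|x_0|=1$, $B=B(x_0,1/10)$ and $N\ge1$. Let $\psi$ be smooth and supported in $\{1/2\le|\xi|\le2\}$. Split it smoothly as $\psi=m_++m_-$, with $\pm x_0\cdot\xi\ge-|\xi|/4$ on the support of $m_\pm$. Put
$$T_\pm(s)=m_\pm(D/N)e^{is|D|},\qquad\langle s\rangle=1+|s|.$$

For $\pm s\ge0$ and $\xi\in\operatorname{supp}m_\pm$,
$$\big|x_0+s\xi/|\xi|\big|^2\ge1+s^2-|s|/2\ge\tfrac38\langle s\rangle^2 .$$
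Hence $\frac12\langle s\rangle\le|x+s\xi/|\xi||\le\frac{11}{10}\langle s\rangle$ for $x\in B$.

Let $\chi_s(y)=\chi(y/\langle s\rangle)$, where $\chi\in C_c^\infty(\mathbb R^3\setminus0)$ equals $1$ on $\{1/4\le|y|\le2\}$. On the support of $1-\chi_s$, the phase $(x-y)\cdot\xi+s|\xi|$ has $\xi$-gradient $\gtrsim\langle s\rangle+|y|$. Integrating by parts in the kernel gives, for every $M$,
$$|T_\pm(s)[(1-\chi_s)g](x)|\lesssim_M(N\langle s\rangle)^{-M}\|g\|_{\dot H^{-1}},\qquad x\in B,\ \pm s\ge0. \tag{3.3}$$

The kernel of any operator of the form $T_\pm(s)$ is $O(N^{3/2})$ in $L^2$. By the dispersive estimate it is $O(N^3\langle Ns\rangle^{-1})$ in $L^\infty$. So it is $O(N^{5/2}|Ns|^{-2/3})$ in $L^6$. Also, $\|\nabla(\chi_sF(g))\|_{6/5}\lesssim\langle s\rangle^{-1}\|\nabla g\|_2^3$. Trading this derivative for a factor $N^{-1}$, we get
$$\|T_\pm(s)[\chi_sF(g)]\|_\infty\lesssim N^{5/6}|s|^{-2/3}\langle s\rangle^{-1}\|\nabla g\|_2^3. \tag{3.4}$$
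The factor $\langle s\rangle^{-1}$ comes from the decay of the coefficient, and it makes (3.4) integrable in $s$.

Apply $m_\pm(D/N)$ to (3.1) for $u_n$. Let $t\to\pm\infty$ along the sequence defining $z_n^\pm$, and then let $n\to\infty$. By (3.3), (3.4) and dominated convergence, $z_U=|D|U+i\partial_tU$ satisfies
$$\psi(D/N)z_U(0)=-i\sum_\pm\int_0^{\pm\infty}T_\pm(s)F(U(s))\,ds\quad\text{on }B. \tag{3.5}$$

*Step 2: boundedness.* Take for $\psi$ the Littlewood–Paley symbol divided by $|\xi|$. Then (3.3)–(3.5) give $\|P_NU(0)\|_{L^\infty(B)}\lesssim N^{-1/6}$. Low frequencies are controlled by Bernstein's inequality. By invariance of the class, $|U|\lesssim_Ar^{-1/2}$.

*Step 3: derivatives.* We show by induction on $k=1,\frac32,2,\dots$ that
$$\|\varphi U(0)\|_{H^k}+\|\varphi\,\partial_tU(0)\|_{H^{k-1}}\le C(k,\varphi,A)$$
for all $\varphi\in C_c^\infty(\mathbb R^3\setminus0)$ and all non-radiative $U$ with bound $A$. The case $k=1$ is clear.

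Assume the claim for $k$. Since $H^k\cap L^\infty$ is an algebra, invariance gives $\|\chi_sF(U(s))\|_{\dot H^k}\lesssim\langle s\rangle^{-1-k}$. Then (3.3), (3.5) and Plancherel's theorem give
$$N\|P_NU(0)\|_{L^2(B)}+\|P_N\partial_tU(0)\|_{L^2(B)}\lesssim N^{-k}.$$
For $\varphi\in C_c^\infty(B)$, interpolate this with the trivial bound
$$N\|\varphi P_NU(0)\|_{H^m}+\|\varphi P_N\partial_tU(0)\|_{H^m}\lesssim N^m,$$
with $m$ large, and sum over $N$. This proves the claim for $k+\frac12$ and such $\varphi$. Scaling and a partition of unity give general $\varphi$.

Higher time derivatives are obtained from the equation, and (3.2) follows by invariance. ∎

## 4. Tame solutions in the exterior cone

We use the spectral-gap method of Agmon–Nirenberg [AN], with powers of $r^2-t^2$ as weights. Such weights also appear in Alexakis–Shao [AS].

In $\mathcal C$ put $t=e^\sigma\sinh\theta$ and $r=e^\sigma\cosh\theta$. A direct computation gives
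$$\mathcal P(rh)=-e^{2\sigma}r\,\Box h,\qquad\mathcal P=\partial_\sigma^2+L,\qquad L=-\partial_\theta^2+\operatorname{sech}^2\theta\;\Delta_{S^2}. \tag{4.1}$$
On spherical harmonics of degree $l$, $L$ is the Pöschl–Teller operator $-\partial_\theta^2-l(l+1)\operatorname{sech}^2\theta$. Its spectrum is $\{-k^2:1\le k\le l\}\cup[0,\infty)$ [LL, §23]. Thus $L$, defined as the direct sum, is self-adjoint on $L^2(\mathbb R\times S^2)$, and
$$\operatorname{spec}L=\{-k^2:k=1,2,\dots\}\cup[0,\infty).$$
In this section $\|\cdot\|$ is the norm of that $L^2$ space.

The space $Y=\bigcap_mH^m(\mathbb R\times S^2)$ is an algebra. Since $\partial_\theta^2=-L+\operatorname{sech}^2\theta\,\Delta_{S^2}$, its topology is given by the seminorms $\|\Delta_{S^2}^aL^bf\|$. Hence bounded functions of $L$ act continuously on $Y$.

Let $\mathcal E_\nu$ be the space of smooth $f:[0,\infty)\to Y$ such that $e^{\nu\sigma}\partial_\sigma^jf$ is bounded in $Y$ for every $j$. Fix a smooth cutoff $\zeta(\sigma)$ equal to $0$ for $\sigma\le1/2$ and to $1$ for $\sigma\ge1$.

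For an integer $K\ge0$, define $G_K(s)=g_K(s,L)$ by
$$g_K(s,\varrho)=1_{s<0}\frac{\sin(\sqrt\varrho\,|s|)}{\sqrt\varrho}\quad(\varrho\ge-K^2),\qquad g_K(s,-k^2)=-\frac{e^{-k|s|}}{2k}\quad(k>K).$$
Each $g_K(\cdot,\varrho)$ is a fundamental solution of $\partial_s^2+\varrho$. Moreover,
$$\|G_K(s)\|\le\begin{cases}e^{-(K+1)s}/(K+1),&s>0,\\ e^{K|s|}/K,&s<0,\ K\ge1,\\ 1+|s|,&s<0,\ K=0.\end{cases} \tag{4.2}$$

**Lemma 4.1.** Let $0<a\le\nu$ and $K<\nu<K+1$. Let $\psi\in\mathcal E_a$ vanish near $\sigma=0$, and extend it by zero. If $\mathcal P\psi\in\mathcal E_\nu$, then
$$\psi=G_K*\mathcal P\psi+\sum_{a\le k\le K}e^{-k\sigma}\phi_k .$$
Here $G_K*\mathcal P\psi\in\mathcal E_\nu$ and $\phi_k\in Y$, and both are bounded in terms of the seminorms of $\mathcal P\psi$.

*Proof.* By (4.2), $e^{\nu s}\|G_K(s)\|$ is integrable. So the convolution and its derivatives are $O(e^{-\nu\sigma})$ in $Y$, on all of $\mathbb R$. The difference $d=\psi-G_K*\mathcal P\psi$ solves $\mathcal Pd=0$.

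On the spectral subspace $L\ge0$, the quantity $\|d'\|^2+\langle Ld,d\rangle$ is conserved and tends to zero. So this component of $d$ is constant, and hence zero.

On $\ker(L+k^2)$ we have $d=e^{k\sigma}\phi_k'+e^{-k\sigma}\phi_k$. The bounds at $\pm\infty$ force $\phi_k'=0$, and they force $\phi_k=0$ unless $a\le k\le\nu$. Finally, $\phi_k$ is a spectral projection of $-(G_K*\mathcal P\psi)(0)$. ∎

**Lemma 4.2 (unique continuation).** Let $U_1,U_2$ be tame. Suppose that $U_1-U_2=O(r^{-m})$ as $r\to\infty$, uniformly in $\mathcal C$, for every $m$. Then $U_1=U_2$ in $\mathcal C$.

*Proof.* Let $\Phi=r(U_1-U_2)$. We have $\partial_\sigma=t\partial_t+r\partial_r$ and $\partial_\theta=r\partial_t+t\partial_r$. So (3.2) bounds all $(\sigma,\theta,\omega)$-derivatives of $\Phi$ by $Cr^{1/2}$. By interpolation on unit cubes, $\Phi\in\mathcal E_\nu$ for all $\nu$. By (4.1) and $e^\sigma\le r$, we also have $|\mathcal P\Phi|\le C|\Phi|$.

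Take $a=\nu=K+\frac12$ in Lemma 4.1, so that the sum is empty. By (4.2), $X=\sup_\sigma e^{\nu\sigma}\|\zeta\Phi\|$ satisfies
$$X\le\frac4K(CX+Ce^\nu),$$
with $C$ independent of $K$. Hence $X\le e^\nu$ for large $K$. Letting $K\to\infty$ gives $\Phi=0$ for $\sigma>1$. The hypothesis is scale invariant, so $\Phi=0$ in $\mathcal C$. ∎

**Lemma 4.3 (expansion).** There is $\delta=\delta(\kappa)>0$ with the following property. Let $U$ be tame, with $r^{1/2}|U|\le\delta$ in $\mathcal C\cap\{r>1\}$. Then, for $r\ge1$ and every $m\ge1$,
$$U(0,x)=\sum_{k=1}^mr^{-k}p_k(\log r,\omega)+O(r^{-m-3/4}),\qquad\partial_tU(0,x)=b(\omega)r^{-2}+O(r^{-11/4}).$$
The $p_k$ are polynomials with coefficients in $C^\infty(S^2)$, and $p_1$ has degree zero. The first expansion may be differentiated with $r\partial_r$ and in $\omega$. All degrees, coefficients and implicit constants are bounded in terms of the indices, $\kappa$ and the constants in (3.2).

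*Proof.* Put $\Psi_j=r\partial_jU$ for $0\le j\le3$, where $\partial_0=\partial_t$. All $(\sigma,\theta,\omega)$-derivatives of $U$ and $\Psi_j$ are $O(r^{-1/2})$. Since $r^{-1/2}=e^{-\sigma/2}\operatorname{sech}^{1/2}\theta$, these functions lie in $\mathcal E_{1/2}$.

Let $\kappa_j(\omega)=r^2\partial_j(\kappa/r)$. By (4.1),
$$\mathcal P\Psi_j=-e^\sigma\operatorname{sech}\theta\;U^2(3\kappa\Psi_j+\kappa_jU),\qquad U=-\int_\sigma^\infty\Big(\tanh\theta\,\Psi_0+\sum_{j=1}^3\omega_j\Psi_j\Big)d\sigma'. \tag{4.3}$$

*Step 1: a first gain.* For $\sigma>0$ we have $e^\sigma\operatorname{sech}\theta\,U^2\le rU^2\le\delta^2$. Put $h(\sigma)=\sum_j\|\Psi_j(\sigma)\|$. Then, for $\sigma>0$,
$$\|\mathcal P(\zeta\Psi_j)(\sigma)\|\le C1_{[0,1]}(\sigma)+C_\kappa\delta^2\Big(h(\sigma)+\int_\sigma^\infty h\Big).$$
For $R\ge1$, let $\rho(\sigma)=e^{\sigma/2}\min(e^{\sigma/4},R)$ and $X_R=\sup_{\sigma\ge0}\rho h<\infty$. The weight satisfies $\rho(\sigma)/\rho(\sigma-s)\le\max(e^{3s/4},e^{s/2})$.

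Lemma 4.1 with $K=0$, together with (4.2), gives $X_R\le C+C_\kappa'\delta^2X_R$. Fix $\delta$ with $C'_\kappa\delta^2\le\frac12$ and let $R\to\infty$. We obtain $h+\|U\|\lesssim e^{-3\sigma/4}$. Interpolating with the $\mathcal E_{1/2}$ bounds on unit $\sigma$-intervals gives $U,\Psi_j\in\mathcal E_{7/10}$.

*Step 2: iteration.* For noninteger $\nu>1$, let $\mathcal A_\nu$ consist of the functions
$$\sum_{1\le k<\nu}e^{-k\sigma}p_k(\sigma)+f,$$
where $f\in\mathcal E_\nu$ and the $p_k$ are $Y$-valued polynomials.

By Step 1, $\mathcal P\Psi_j\in\mathcal E_{11/10}$. So Lemma 4.1 and (4.3) give $U,\Psi_j\in\mathcal A_{11/10}$, with coefficients independent of $\sigma$.

Suppose that $U,\Psi_j\in\mathcal A_\nu$, where $\nu\in\{1.1,\,1.6,\,2.1,\dots\}$. Every term in these expansions lies in $\mathcal E_{3/4}$. Therefore (4.3) gives $\mathcal P\Psi_j\in\mathcal A_{\nu+1/2}$.

Each explicit term $e^{-k\sigma}p$ of $\mathcal P\Psi_j$ equals $\mathcal P(e^{-k\sigma}q)$ for some polynomial $q$. Indeed, we must solve
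$$(\partial_\sigma^2-2k\partial_\sigma+L+k^2)q=p.$$
On $\ker(L+k^2)$, the operator $\partial_\sigma(\partial_\sigma-2k)$ maps polynomials onto polynomials. On the orthogonal complement, $L+k^2$ is boundedly invertible, and a finite Neumann series gives $q$.

Subtract these terms $e^{-k\sigma}q$ from $\Psi_j$, multiply by $\zeta$, and apply Lemma 4.1. This gives $\Psi_j\in\mathcal A_{\nu+1/2}$, and then (4.3) gives $U\in\mathcal A_{\nu+1/2}$. Each step has bounds depending only on the stated quantities. Setting $\theta=0$, where $\sigma=\log r$, finishes the proof. ∎

## 5. The Liouville theorem

**Proposition 5.1.** A tame solution with $\sup_t\|\vec U(t)\|_{\mathcal H}<\infty$ is independent of $t$.

Together with Proposition 3.1, this shows that **every non-radiative $U$ is stationary**. Theorem 2 is the case of a constant sequence $u_n=u$.

In the proof, constants may depend on $U$.

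### Step 1: the nonlinear region grows sublinearly

We claim that, for each $A$,
$$r^{1/2}U(t,x)\to0\quad\text{as }r\to\infty,\text{ uniformly for }|t|\le Ar. \tag{5.1}$$
If not, then for some $R_n\to\infty$ the functions $R_n^{1/2}U(R_nt,R_nx)$ converge to a tame $V\neq0$. Since $\vec U(0)\in\mathcal H$, we have $\vec V(0)=0$. By finite speed of propagation, $V=0$ in $\mathcal C$.

Fix $t_0$. Taylor's formula in time and (3.2) give $|V(t+t_0,x)|\le C_m|t_0|^mr^{-m-1/2}$ in $\mathcal C$, for every $m$. By Lemma 4.2, $V(t_0)=0$. Since $t_0$ is arbitrary, this is a contradiction, and (5.1) holds.

Define
$$M(T)=\sup\Big(\{1\}\cup\{|x|:\ |x|^{1/2}|U(t,x)|\ge\delta\text{ for some }|t|\le T\}\Big).$$
This function is nondecreasing. By (5.1) it is finite, and $M(T)=o(T)$.

### Step 2: the coefficients at infinity are polynomials in time

Let $T$ be large, $|t_0|\le T$ and $\mu\ge M(2T)$. Then $r^{1/2}|U(t,x)|\le\delta$ whenever $r>\max(\mu,|t-t_0|)$. For $|t|\le2T$ this follows from the definition of $M$. For $|t|>2T$ we have $r>|t|/2>M(|t|)$.

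So Lemma 4.3 applies to $\mu^{1/2}U(t_0+\mu t,\mu x)$. We obtain functions $a_k(t,y,\omega)$, polynomial in $y$, such that for $|t|\le T$ and $r\ge\mu\ge M(2T)$,
$$|a_k(t,y,\omega)|\lesssim_k\mu^{k-1/2}(1+|y-\log\mu|)^{C_k}, \tag{5.2}$$
$$\Big|U(t,x)-\sum_{k=1}^mr^{-k}a_k(t,\log r,\omega)\Big|\lesssim_m\mu^{m+1/4}r^{-m-3/4}. \tag{5.3}$$
By uniqueness of asymptotic expansions, the $a_k$ do not depend on $T$ or $\mu$. Their coefficients are continuous in $t$, being successively defined as locally uniform limits.

Integrate (1.1) against a test function of $t$ and compare expansions. In distributions we get
$$\partial_t^2a_k=\big[(\partial_y-k+2)(\partial_y-k+3)+\Delta_{S^2}\big]a_{k-2}+\kappa\sum_{i+j+l=k-1}a_ia_ja_l,$$
where $a_k=0$ for $k\le0$. By induction, each $a_k$ is a polynomial in $(t,y)$. Taking $\mu=T=|t|$ in (5.2) gives
$$\deg_ta_k\le k-1. \tag{5.4}$$

Thus $a_1=a_1(\omega)$, and $a_2$ is affine in $t$. Integrating the expansion of $\partial_tU$ in time identifies its leading coefficient with $\partial_ta_2$, which therefore depends on $\omega$ only. In the range of (5.3) we conclude that
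$$|U|+r|\nabla U|\lesssim r^{-1}+\mu^{5/4}r^{-7/4},\qquad|\partial_tU-r^{-2}\partial_ta_2|\lesssim\mu^{5/4}r^{-11/4}. \tag{5.5}$$

### Step 3: the virial identity

Let $\Lambda=x\cdot\nabla+\frac12$. For $x\ne0$,
$$\partial_t(U_t\Lambda U)=-U_t^2+\operatorname{div}\Big[\nabla U\,\Lambda U+x\Big(\frac{U_t^2-|\nabla U|^2}2+\frac{\kappa U^4}{4r}\Big)\Big].$$
The vector field in brackets is $O(re)$, where $e=|\nabla_{t,x}U|^2+U^2/r^2$.

Let $0\le\eta\le1$ be smooth, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Put
$$Z_R=-\int\eta(x/R)^2\,U_t\Lambda U\,dx,\qquad\mathcal K_R=\int\eta(x/R)^2\,U_t^2\,dx .$$
An additional cutoff at $r\sim\epsilon$ produces, on a bounded time interval, an error $\lesssim\iint_{r\sim\epsilon}e$. This tends to zero with $\epsilon$. So $Z_R$ is locally Lipschitz, and (5.5) gives
$$Z_R'=\mathcal K_R+O\big(R^{-1}+(\mu/R)^{5/2}\big),\qquad|t|\le T,\quad R\ge\mu\ge M(2T). \tag{5.6}$$

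### Step 4: the case $\liminf_{T\to\infty}\log M(T)/\log T<1/2$

Choose $0<\gamma<1/2$ and $T_n\to\infty$ with $\mu_n:=T_n^\gamma\ge M(2T_n)$. By (5.2), $a_2(T_n,y,\omega)=o(T_n)$, so $\partial_ta_2=0$.

By (5.5), the integral $Z=-\int U_t\Lambda U\,dx$ then converges absolutely. Letting $R\to\infty$ in (5.6) gives $Z'=\mathcal K:=\|U_t\|_2^2$.

For $|t|\le T_n$, (3.2) and (5.5) give
$$\|\Lambda U\|_{L^2(r<\mu_n^2)}\lesssim\mu_n,\qquad\int_{r>\mu_n^2}|U_t\Lambda U|\,dx\lesssim\mu_n^{-1/4}.$$
Hence $|Z|\lesssim\mu_n\mathcal K^{1/2}+\mu_n^{-1/4}$.

Suppose $Z(t_0)>0$. Since $Z$ is nondecreasing, for large $n$ we have $Z'\gtrsim Z^2/\mu_n^2$ on $[t_0,T_n]$. Integrating gives $T_n-t_0\lesssim T_n^{2\gamma}/Z(t_0)$, which is impossible. The case $Z(t_0)<0$ is excluded in the same way, backward in time.

So $Z\equiv0$, and therefore $U_t\equiv0$.

### Step 5: the case $\liminf_{T\to\infty}\log M(T)/\log T\ge1/2$ is impossible

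*Choice of scales.* Since $M(T)=o(T)$, there are $T_n\to\infty$ with $M(4T_n)\le4M(T_n)$. Choose $|t_n|\le T_n$ and $x_n$ such that
$$\lambda_n:=|x_n|\ge M(T_n)/2,\qquad\lambda_n^{1/2}|U(t_n,x_n)|\ge\delta.$$
Then $\lambda_n\to\infty$ and $\lambda_n\le M(|t_n|)\le2\lambda_n$. Passing to a subsequence, and reversing time if necessary, we have
$$t_n\to+\infty,\qquad\epsilon_n:=\lambda_n/t_n\to0,\qquad\frac{\log\lambda_n}{\log t_n}\to\gamma\in[\tfrac12,1].$$
The estimates of Steps 2 and 3 hold with $T=2t_n$ and $\mu=8\lambda_n$.

*The limiting coefficients.* If $a_k\not\equiv0$, let $t^{d_k}y^{j_k}c_k(\omega)$ be its leading monomial, ordering first by the degree in $t$. Since $1\ll\log\lambda_n\le\log t_n$,
$$\lambda_n^{1/2-k}a_k(t_n\tau,y+\log\lambda_n,\omega)=\beta_{k,n}\big(\tau^{d_k}c_k(\omega)+o(1)\big)$$
locally uniformly in $(\tau,y,\omega)$, where
$$\beta_{k,n}=\lambda_n^{1/2-k}\,t_n^{d_k}(\log\lambda_n)^{j_k}.$$
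By (5.2), $\beta_{k,n}$ is bounded in $n$. So we may assume $\beta_{k,n}\to\beta_k$ for all $k$. Taking logarithms shows that
$$\beta_k\neq0\ \Longrightarrow\ d_k=\gamma\,(k-\tfrac12). \tag{5.7}$$
Put $q_k=\beta_kc_k$, and put $q_k=0$ if $a_k\equiv0$.

*The limit is a pure dilation.* Fix $\tau\in[\frac12,\frac32]$. Let $V^\tau$ be any subsequential limit of the tame solutions $\lambda_n^{1/2}U(t_n\tau+\lambda_nt,\lambda_nx)$. Note that $t_n\tau+\lambda_nt=t_n(\tau+\epsilon_nt)$. So (5.3) and (5.7) give
$$\Big|V^\tau(t,x)-\sum_{k=1}^m\tau^{\gamma(k-1/2)}q_k(\omega)r^{-k}\Big|\lesssim_mr^{-m-3/4}\qquad(r\ge8),$$
uniformly in $t\in\mathbb R$.

We now apply Lemma 4.2 three times.

1. Comparing $V^\tau$ with its time translates shows that it is independent of $t$.
2. Let $Q=V^1$. Then $V^\tau$ and $Q_{\tau^\gamma}$ have the same expansion, so $V^\tau=Q_{\tau^\gamma}$.
3. By the choice of $x_n$, $Q\neq0$. Comparing $Q$ with $0$ shows that some $q_k\ne0$.

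For that $k$, (5.7) gives $\gamma=2d_k/(2k-1)$. By parity $\gamma\ne\frac12$, and by (5.4) $\gamma<1$. Thus
$$\tfrac12<\gamma<1,\qquad t_n/\lambda_n^2\to0. \tag{5.8}$$
Moreover, for each $\tau$, the function $U_n(\tau,x):=\lambda_n^{1/2}U(t_n\tau,\lambda_nx)$ converges to $Q_{\tau^\gamma}$ in $C^1_{\rm loc}(\mathbb R^3\setminus0)$.

*The virial identity in the limit.* Let $\eta_n(x)=\eta(\epsilon_nx)$. By (3.2), $|\Lambda U_n|\lesssim r^{-1/2}$. By (5.5),
$$|\Lambda U_n|\lesssim\lambda_n^{-1/2}r^{-1}+r^{-7/4}\qquad(r\ge8).$$
On the support of $\eta_n$, the first term has squared $L^2$ norm $O(t_n/\lambda_n^2)=o(1)$. Hence $\eta_n\Lambda U_n$ is bounded in $L^\infty_\tau L^2_x$, and it converges strongly in $L^2_{\tau,x}$ to $(\Lambda Q)_{\tau^\gamma}$.

In particular, $m_Q:=\|\Lambda Q\|_2^2$ is finite. It is positive, since a nonzero $Q=O(r^{-1})$ cannot be homogeneous of degree $-1/2$.

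Put
$$\tilde Z_n=-\int\eta_n^2\,\partial_\tau U_n\,\Lambda U_n\,dx,\qquad\tilde{\mathcal K}_n=\|\eta_n\partial_\tau U_n\|_2^2 .$$
Take $R=t_n$ in (5.6) and multiply by $\epsilon_n^{-2}$. This gives
$$\tilde Z_n'=\tilde{\mathcal K}_n+O(t_n/\lambda_n^2+\epsilon_n^{1/2})=\tilde{\mathcal K}_n+o(1)\quad\text{on }[\tfrac12,\tfrac32]. \tag{5.9}$$
By Cauchy–Schwarz, $\tilde Z_n'\ge c\tilde Z_n^2-1$. So $\tilde Z_n$ is uniformly bounded on $[\frac34,\frac54]$, since a large value there would force blow-up inside $[\frac12,\frac32]$.

By (5.9), $\eta_n\partial_\tau U_n$ is then bounded in $L^2([\frac34,\frac54]\times\mathbb R^3)$. Its weak limit must be
$$\partial_\tau Q_{\tau^\gamma}=-\frac\gamma\tau(\Lambda Q)_{\tau^\gamma}.$$
It follows that $\tilde Z_n\to\gamma\tau^{2\gamma-1}m_Q$ in distributions. By weak lower semicontinuity, (5.9) gives
$$\gamma(2\gamma-1)\,\tau^{2\gamma-2}m_Q\ \ge\ \gamma^2\,\tau^{2\gamma-2}m_Q .$$
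So $\gamma\ge1$, which contradicts (5.8). This proves Proposition 5.1. ∎

## 6. Proof of Theorem 1

Extend $u$ to all of $\mathbb R$ by (3.1), with $f=1_{[0,T_+)}F(u)$. The extension belongs to some $\mathcal U_A$ and is a free wave outside $(0,T_+)$. Let $z^-=z(0)$, and fix a radiation $z^+$. Let $v$ be the free wave with
$$|D|v+i\partial_tv=e^{-it|D|}z^+.$$
If $T_+<\infty$, then $\vec u(t)\rightharpoonup\vec v(T_+)$ as $t\uparrow T_+$.

Given $t_n\uparrow T_+$, put $g_n=\vec u(t_n)-\vec v(t_n)$.

### Step 1: all dilation limits are stationary

Suppose that $(g_n)_{1/\lambda_n}$ has a nonzero weak limit along a subsequence. Then $(t_n,\lambda_n)$ leaves every compact subset of $\mathbb R\times(0,\infty)$. Indeed, otherwise $T_+<\infty$, and in that case $g_n\rightharpoonup0$.

It follows that, for each free wave $\phi$, the waves $\lambda_n^{1/2}\phi(t_n+\lambda_nt,\lambda_nx)$ tend weakly to zero. So the functions
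$$u_n(t,x)=\lambda_n^{1/2}u(t_n+\lambda_nt,\lambda_nx)$$
belong to $\mathcal U_A$ and have radiations $z_n^\pm\rightharpoonup0$.

The derivatives $\partial_tz_n$ are bounded in $\dot H^{-1}$. By Arzelà–Ascoli, we may assume that $\vec u_n(t)\rightharpoonup\vec U(t)$ for all $t$.

Let $I_n$ be the interval $[0,T_+)$ in the rescaled time. If $t\notin I_n$ for infinitely many $n$, then $z_n(t)=e^{-it|D|}z_n^\pm$ for those $n$, and so $\vec U(t)=0$. Consequently $1_{I_n}(t)F(u_n(t))\rightharpoonup F(U(t))$ for every $t$.

Thus $U$ is non-radiative, and hence stationary. The weak limit of $(g_n)_{1/\lambda_n}$ is therefore $(Q,0)$, with $Q$ stationary. Since $Q\ne0$, every $t$ lies in $I_n$ for large $n$. This gives $\lambda_n\ll\ell(t_n)$.

### Step 2: extraction of the bubbles

Subtract such limits from $g_n$ one at a time. After each subtraction, the remainder has weak limit zero at all scales already used. So a new nonzero limit occurs at a scale whose ratio to each earlier scale tends to $0$ or $\infty$. It is then also a dilation limit of $g_n$, and Step 1 applies to it.

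Each subtraction lowers the squared norm by at least $c_0^2-o(1)$, so the process stops. Along a subsequence we obtain
$$g_n=(B_n,0)+w_n,\qquad B_n=\sum_{j=1}^J(Q_j)_{\lambda_{j,n}}.$$
The scales are as in the theorem, and every sequence of dilates of $w_n$ tends weakly to zero. It remains to prove that $\|w_n\|_{\mathcal H}\to0$.

### Step 3: the remainder is almost free outside the cone

Fix $t_*<T_+$. Put
$$\alpha(t_*)=\|v\|_{S([t_*,T_+)\times\mathbb R^3)},\qquad\Omega_n=\{t_*\le t<T_+,\ r>|t-t_n|\}.$$
Note that $\alpha(t_*)\to0$ as $t_*\uparrow T_+$.

The function $h_n=u-B_n$ has data $\vec v(t_n)+w_n$ at time $t_n$. It solves
$$\Box h_n=E_n:=F(u)-\sum_jF\big((Q_j)_{\lambda_{j,n}}\big).$$
By finite speed of propagation, in $\Omega_n$ it agrees with the solution that has the same data and the source $1_{\Omega_n}E_n$.

By Lemma 2.1(b), the free evolution of these data has $S(\Omega_n)$ norm at most $\alpha(t_*)+o(1)$. By Lemma 2.1(a), $\|B_n\|_{S(\Omega_n)}$ is bounded. The cross terms in $F(B_n)$ tend to zero in $L^1L^2(\Omega_n)$. To see this, approximate each $Q_j$ in $\dot H^1$ by elements of $C_c^\infty(\mathbb R^3\setminus0)$, and use (2.1) and Lemma 2.1(a).

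So on every time slab $\Omega'$ of $\Omega_n$,
$$\|1_{\Omega'}E_n\|_{L^1L^2}\lesssim\|B_n\|_{S(\Omega')}^2\|h_n\|_{S(\Omega')}+\|h_n\|_{S(\Omega')}^3+o(1).$$
Split $\Omega_n$ into a bounded number of slabs on each of which $\|B_n\|_S$ is small. Apply (2.2) and a continuity argument on each slab in turn, moving away from $t_n$. For $t_*$ close to $T_+$ we obtain
$$\limsup_n\|1_{\Omega_n}E_n\|_{L^1L^2}\le C\alpha(t_*), \tag{6.1}$$
with $C$ independent of $t_*$.

### Step 4: the exterior energy at time $t_*$

Let $\beta(t_*)=\|\nabla_{t,x}(u-v)(t_*)\|_{L^2(r>T_+-t_*)}$, interpreted as zero if $T_+=\infty$. We claim that $\beta(t_*)\to0$ as $t_*\uparrow T_+$.

Suppose $T_+<\infty$, and let $u^\sharp$ be the local solution with data $\vec v(T_+)$ at time $T_+$. For $\epsilon>0$, put $y(t)=\|(u-u^\sharp)(t)\|_{L^6(r>\epsilon+T_+-t)}$. Finite speed of propagation, the energy inequality and Sobolev's inequality give
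$$y(t)\le C\epsilon^{-1}\int_t^{T_+}y(s)\,ds.$$
So $y=0$. Hence $u=u^\sharp$ for $r>T_+-t$. The claim follows, because $\vec u^\sharp(t)-\vec v(t)\to0$ in $\mathcal H$.

### Step 5: the remainder tends to zero

We use the Lax–Phillips decomposition [LP, Chapter IV]. In three dimensions, $\mathcal H$ is the orthogonal direct sum of two subspaces $D_+$ and $D_-$. The subspace $D_\pm$ consists of the data whose free waves satisfy $\nabla_{t,x}\phi=0$ for $r<\pm t$.

Let $\phi$ be a free wave with $\vec\phi(t_n)\in D_\pm$ of norm one. Let $t\in[t_*,T_+)$ with $\pm(t-t_n)\ge0$. At such times $\nabla_{t,x}\phi$ is supported in $r\ge|t-t_n|$. The energy identity gives
$$|\langle w_n,\vec\phi(t_n)\rangle|\le\|1_{\Omega_n}E_n\|_{L^1L^2}+|\langle\vec u(t)-\vec v(t),\vec\phi(t)\rangle|+\|\nabla B_n\|_{L^2(r>|t-t_n|)} .$$

For $D_+$, let $t\uparrow T_+$, along the sequence defining $z^+$ if $T_+=\infty$. The second term tends to zero. The third tends to zero if $T_+=\infty$. Otherwise it tends to $\|\nabla B_n\|_{L^2(r>\ell(t_n))}=o_n(1)$.

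For $D_-$, take $t=t_*$. The second term is at most $\beta(t_*)+o_n(1)$, and the third is $o_n(1)$.

These bounds are uniform in $\phi$. Together with (6.1), they give
$$\limsup_n\|w_n\|_{\mathcal H}\lesssim\alpha(t_*)+\beta(t_*).$$
Letting $t_*\uparrow T_+$ proves Theorem 1. ∎

## 7. Proof of Corollary 3

If $Q$ is radial and stationary, then $\rho(y)=r^{1/2}Q$, with $y=\log r$, is an $H^1(\mathbb R)$ solution of $\rho''=\rho/4-\rho^3$. So $Q$ is $0$ or $\pm W_\lambda$. Note that $\max rW^2=1/2$.

**Claim.** There is $\epsilon_0>0$ with the following property. If $Q$ is stationary, and $\|\nabla(Q-B)\|_2\le\epsilon_0$ for some radial $B$ with $rB^2\le2/3$, then $Q$ is radial.

Let $R$ be a rotation and $\varphi=Q-Q\circ R$. The spherical means of $\varphi$ vanish, so $\int\varphi^2/r^2\le\frac49\|\nabla\varphi\|_2^2$. We also have $Q^2\le\frac{17}{16}B^2+17(Q-B)^2$. Testing the equation for $\varphi$ against $\varphi$ gives
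$$\|\nabla\varphi\|_2^2\le\frac32\int\frac{Q^2+(Q\circ R)^2}{r}\,\varphi^2\le\Big(\frac{17}{18}+C\epsilon_0^2\Big)\|\nabla\varphi\|_2^2 .$$
Thus $\varphi=0$ if $\epsilon_0$ is small, which proves the claim.

Now define
$$d(t)=\inf_{\lambda_1,\dots,\lambda_J}\Big[\Big\|\vec u(t)-\vec v(t)-\sum_j(\iota_jW_{\lambda_j},0)\Big\|_{\mathcal H}+\sum_{j<J}\frac{\lambda_j}{\lambda_{j+1}}\Big].$$
This function is continuous, and $\liminf_{t\to T_+}d(t)=0$.

Suppose that $d(t)\not\to0$. Then for any sufficiently small $\epsilon>0$ there are $t_n\uparrow T_+$ with $d(t_n)=\epsilon$. Choose $B_n=\sum_j\iota_jW_{\lambda_{j,n}}$ for which the bracket is at most $2\epsilon$. For small $\epsilon$ we have $rB_n^2\le2/3$.

Apply Theorem 1 to $t_n$. Each resulting bubble is within $2\epsilon$ of a weak limit of dilates of $B_n$. By the claim, it is a dilate of $\pm W$.

Let $B_n'$ be the sum of these bubbles. By the radial Sobolev inequality, $\sup r^{1/2}|B_n-B_n'|\lesssim\epsilon$ for large $n$. As functions of $\log r$, both $r^{1/2}B_n$ and $r^{1/2}B'_n$ are sums of widely separated translates of $\pm2^{-1/2}\operatorname{sech}(y/2)$. So for small $\epsilon$ they have the same number of bumps and the same ordered signs.

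It follows that $d(t_n)\to0$ along a subsequence, which is a contradiction. ∎
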